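\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\vv}{\boldsymbol{v}}
\newcommand{\vB}{\boldsymbol{B}}
\newcommand{\vU}{\boldsymbol{U}}
\newcommand{\vb}{\boldsymbol{b}}
\newcommand{\vf}{\boldsymbol{f}}
\newcommand{\vg}{\boldsymbol{g}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vE}{\boldsymbol{E}}
\newcommand{\ve}{\boldsymbol{e}}
\newcommand{\vnu}{\boldsymbol{\nu}}
\newcommand{\vphi}{\boldsymbol{\varphi}}
\newcommand{\vpsi}{\boldsymbol{\psi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
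\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\bfseries\Large On the loss of uniqueness from smooth data for the
magnetohydrodynamic system in a three dimensional domain with one singular
boundary point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the viscous and resistive magnetohydrodynamic system without external
force, with no-slip and perfectly conducting wall. We construct a bounded domain,
smooth except at one point, and smooth compactly supported initial data which
have a continuum of Leray--Hopf solutions. These solutions are regular and coincide
up to a finite time, blow up at that time, and separate afterwards. All of them
satisfy the energy equality and are bounded in weak $L^3$.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a bounded domain whose boundary is smooth except possibly
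at the origin, and let $\vnu$ be the exterior unit normal. We consider a conducting
incompressible fluid which fills $\Omega$ and adheres to a perfectly conducting wall.
Its velocity $\vv$, pressure $p$ and magnetic field $\vB$ satisfy
\begin{equation}
\left\{\begin{aligned}
&\vv_t-\Delta\vv+(\vv\cdot\nabla)\vv+\nabla p+\vB\times\curl\vB=0&&\text{in }\Omega\times(0,\infty),\\
&\vB_t+\curl\curl\vB+(\vv\cdot\nabla)\vB-(\vB\cdot\nabla)\vv=0&&\text{in }\Omega\times(0,\infty),\\
&\dv\vv=0,\quad\dv\vB=0&&\text{in }\Omega\times(0,\infty),\\
&\vv=0,\quad\vnu\cdot\vB=0,\quad\curl\vB\times\vnu=0&&\text{on }\partial\Omega\times(0,\infty),\\
&\vv(0)=\boldsymbol{a},\quad\vB(0)=\vb&&\text{in }\Omega.
\end{aligned}\right.\tag{MHD}\label{MHD}
\end{equation}

The $L^2$ theory of \eqref{MHD} in smooth domains goes back to Ladyzhenskaya and
Solonnikov \cite{LS}, Duvaut and Lions \cite{DL} and Sermange and Temam \cite{ST}.
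It gives global weak solutions and unique local strong solutions. For data which are
small in $L^3$, a unique global strong solution was obtained by Yoshida and Giga
\cite{YG} in bounded domains and by Yamaguchi \cite{Y} in exterior domains. These
theorems leave open whether large smooth data also determine the motion for all time.

Two parts of this question have recently been studied with success. The first is
non-uniqueness. Following the program of Jia and \v{S}ver\'ak \cite{JS}, Albritton,
Bru\'e and Colombo \cite{ABC} found non-unique Leray--Hopf solutions of the
Navier--Stokes equations with a singular force; see Xu and Zhang \cite{XZ} for the
forced magnetohydrodynamic system. The force was removed by Hou, Wang and Yang
\cite{HWY}, Hou, Qin, Song and Zhang \cite{HQSZ} and Cadiot, Ionescu, Jia and Palasek
\cite{CIJP}. In these three works the initial velocity is singular and does not
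belong to $L^3$. Non-uniqueness from smooth data is known for solutions outside the
Leray--Hopf class; see Cheskidov, Dai and Palasek \cite{CDP} and Dai \cite{D}.

The second part is blow-up. For the Navier--Stokes equations with a smooth force it
was obtained by OpenAI \cite{O} (see Lei and Ren \cite{LR}). According to \cite{S}, a
computer-assisted example without force has been announced by Alp\"oge and Buckmaster.

A singularity by itself does not destroy uniqueness. For that, the flow has to produce
a singular state of the special kind from which several motions can start. To our
knowledge no example of this has been given, in any domain, for the unforced system
\eqref{MHD} or for the unforced Navier--Stokes equations. The purpose of this paper is
to give one for \eqref{MHD}.

Our flows are axisymmetric, with no swirl and with a purely azimuthal magnetic field.
In $\R^3$ such flows are globally regular, as Lei \cite{L} proved. Our domain touches
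the axis at one point. Domains of this type, and the reflection symmetry used below,
occur in the regularity results of Zhang \cite{Z} and of Li, Pan, Yang, Zeng, Zhang
and Zhao \cite{LPYZZZ} for the Navier--Stokes equations with slip conditions.

The idea of transferring energy to small scales by a self-similar circuit with a
delayed switch is due to Tao \cite{T}, who realized it by changing the nonlinearity.
Here the equations are unchanged, and the circuit is formed by thin channels in the
wall. Non-uniqueness which enters from infinitely small scales is known for shell
models; see Mailybaev \cite{M} and Palasek \cite{P}. The reduction of a diffusion in
thin tubes to a graph is classical (see, e.g., \cite{FW}). What we need is a nonlinear
version which is uniform in time and in the number of scales.

We use cylindrical coordinates $(r,\theta,z)$. The spaces $L^2_\sigma$ and
$H^1_{0,\sigma}$ are the closures in $L^2$ and $H^1$ of the set $C^\infty_{0,\sigma}$
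of smooth solenoidal fields with compact support, and $L^{3,\infty}$ is the weak $L^3$
space. We write $\|\cdot\|_q$ for the $L^q$ norm and $\vU=(\vv,\vB)$. For a set $E$ we put
\[
\langle\vB\rangle_E=\int_E r^{-1}B_\theta\,dx\Big/\int_E r^{-2}\,dx ,
\]
which is a mean value of $rB_\theta$. We call $\vU$ a \emph{Leray--Hopf solution with
energy equality} if
\[
\vU\in C([0,\infty);L^2_\sigma\times L^2_\sigma)\cap L^2(0,\infty;H^1_{0,\sigma}\times H^1)
\cap L^4(0,\infty;L^4),
\]
if it takes the initial data, if for all $\vphi\in H^1_{0,\sigma}$ and $\vpsi\in H^1$
\begin{equation}\label{weak}
\begin{aligned}
\tfrac{d}{dt}(\vv,\vphi)+(\nabla\vv,\nabla\vphi)&=(\vv\otimes\vv-\vB\otimes\vB,\nabla\vphi),\\
\tfrac{d}{dt}(\vB,\vpsi)+(\curl\vB,\curl\vpsi)&=(\vv\times\vB,\curl\vpsi),
\end{aligned}
\end{equation}
and if $\|\vU(t)\|_2^2+2\int_0^t(\|\nabla\vv\|_2^2+\|\curl\vB\|_2^2)\,dt'=\|\vU(0)\|_2^2$
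for all $t$.

Our first theorem is about smooth domains. It says that a perturbation of arbitrarily
small energy, applied at the right moment, changes the flow by a fixed amount. Given
$\Lambda>1$, we set $\Sigma_m=\{\Lambda^{-m}<|x|\le\Lambda^{1-m}\}$.

\begin{theorem}[Uniform estimates and sensitivity]\label{thm1}
There exist constants $\Lambda>1$ and $I_0,W,C>0$, a bounded axisymmetric domain
$\Omega$, sets $H,R\subset\Omega$, a field $\vb\in C^\infty_{0,\sigma}(\Omega)$ and
bounded $C^\infty$ domains $\Omega_N$, $N\ge1$, with the following properties.
The boundary of $\Omega$ is $C^\infty$ except at the origin, near which $\Omega$ is
invariant under $x\mapsto x/\Lambda$. The domains $\Omega_N$ and $\Omega$ coincide in
$\{|x|>\Lambda^{-N}\}$.

For each $N$ there are times $0=T_0^N<\dots<T_N^N$ and a smooth solenoidal field
$\vg_N$, vanishing for $t\le T_N^N$, with
$\|\vg_N\|_{L^1(0,\infty;L^2)}\le C\Lambda^{-N/2}$. For $0\le\zeta\le1$, the problem
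\eqref{MHD} in $\Omega_N$ with data $(0,\vb)$ and with $\zeta\vg_N$ on the right of the
second equation has a global strong solution, for which the following hold.

\noindent{\normalfont(i)} For all $m$ and $t$,
\[
\Lambda^{-m/2}\|\nabla\vv(t)\|_{L^2(\Omega_N\cap\Sigma_m)}
+\Lambda^{-m/4}\|\vU(t)\|_{L^4(\Omega_N\cap\Sigma_m)}\le C .
\]
If $t\le T_n^N$ and $m\ge n$, the right side can be replaced by $C(2\Lambda)^{n-m}$.
For fixed $m$ and $t_1$, $\vv_t$ is bounded in $L^2((\Omega_N\cap\Sigma_m)\times(0,t_1))$
uniformly in $N$ and $\zeta$.

\noindent{\normalfont(ii)} We have
$W\Lambda^{-2n}\le T^N_{n+1}-T^N_n\le C\Lambda^{-2n}$ for $n<N$, and
$\langle\vB(t)\rangle_{\Lambda^{-n}H}\ge0.4I_0$ for $T_n^N\le t\le T_N^N$.

\noindent{\normalfont(iii)} If $0\le n\le N$ and
$W\Lambda^{-2n}\le t-T^N_N\le2W\Lambda^{-2n}$, then
$\langle\vB(t)\rangle_{\Lambda^{-n}R}$ is at most $0.01I_0$ when $\zeta=0$ and at least
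$0.09I_0$ when $\zeta=1$.
\end{theorem}

Letting $N\to\infty$ we obtain the main result.

\begin{theorem}[Blow-up and loss of uniqueness]\label{thm2}
Let $\Omega$ and $\vb$ be as in Theorem~\ref{thm1}. The unforced problem \eqref{MHD}
with data $(0,\vb)$ has a continuum of distinct Leray--Hopf solutions with energy
equality, all of which belong to $L^\infty(0,\infty;L^{3,\infty}(\Omega))$. There is
$T\in(0,\infty)$ such that:

\noindent{\normalfont(i)} These solutions coincide on $[0,T]$. They are smooth on
$(\overline\Omega\setminus\{0\})\times(0,T)$, and for every $T'<T$
\[
\vU\in L^\infty(0,T';L^\infty(\Omega)\cap W^{1,3}(\Omega)),\qquad
\vU_t\in L^\infty(0,T';L^2(\Omega)).
\]

\noindent{\normalfont(ii)} With some $c>0$, for $t<T$ close to $T$,
\[
\|\vB(t)\|_\infty\ge c(T-t)^{-1/2},\qquad\|\vB(t)\|_3^3\ge c\,|\log(T-t)| .
\]

\noindent{\normalfont(iii)} Two of the solutions differ at a sequence of times which
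decreases to $T$.
\end{theorem}

\begin{remark}
The singular boundary point is essential to our proof. The domain is infinitely
connected and is not Lipschitz at the origin. We do not prove non-uniqueness in a
smooth domain, in an exterior domain, or for the Navier--Stokes equations alone. Note,
however, that by (i) the solution is bounded up to the singular point before the time
$T$. The proof does not use a computer.
\end{remark}

Section~\ref{sec2} contains the construction of the domain and some inequalities in it.
In Section~\ref{sec3} we reduce \eqref{MHD} to a chain of ordinary differential
equations and prove Theorem~\ref{thm1}. Theorem~\ref{thm2} is deduced in
Section~\ref{sec4}.

\section{Preliminaries}\label{sec2}

The parameters are chosen in the order
\[
A\gg1,\quad\Lambda\gg1,\quad\gamma\ll1,\quad r_*\ll1,\quad\lambda\gg1,\quad W\gg1,\quad\eps\ll1,
\]
each depending on the preceding ones, and none on $N$. We put
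\[
s=\Lambda^{-3/2},\quad\alpha=\Lambda^{-1/2},\quad\Xi=\Lambda^{1/2}/A,\quad k=10^{-4},\quad
\delta=W\eps,\quad I_0=\lambda/\eps,\quad\tau=t/W .
\]
Until the end of the 2nd step of Section~\ref{sec3}, $C$ is independent of $W$ and
$\eps$, while $K$ may depend on $W$ but not on $\eps$.

All our domains are axisymmetric, symmetric about $\{z=0\}$ and disjoint from the axis.
We look for axisymmetric solutions
\[
\vv=v_r\ve_r+v_z\ve_z,\qquad\vB=I_0\,r^{-1}J\,\ve_\theta ,
\]
with $v_r$ even and $v_z$, $J$ odd in $z$, and we work in the upper half $\{z>0\}$.
After a change of the pressure, \eqref{MHD} becomes
\begin{align}
&\vv_t-\Delta\vv+(\vv\cdot\nabla)\vv+\nabla p=\vf:=\tfrac12I_0^2J^2\nabla r^{-2},\qquad\dv\vv=0,\label{eqv}\\
&(\partial_t+\vv\cdot\nabla)(r^{-2}J)=\dv(r^{-2}\nabla J)+W^{-1}r^{-2}\sigma .\label{eqJ}
\end{align}
Here $\vv=0$ and $\partial_\nu J=0$ on the wall, and $J=v_z=0$ on $\{z=0\}$. The smooth
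source $\sigma\ge0$ corresponds to $\zeta\vg_N$. In a smooth bounded domain at positive
distance from the axis, the two dimensional theory (see \cite{ST}) applies to this system.
For data in $C_0^\infty$ it gives a unique global strong solution, which is continuous in
$H^2$, smooth for $t>0$, and continuous in $\zeta$. By the maximum principle, $J\ge0$ in
$\{z>0\}$ if this holds initially.

\subsection*{The network}

A \emph{cell} is a graph whose vertices $H,S,X,P,V,R,L,G,G'$ are called \emph{tanks}.
Its edges are called \emph{channels}. The tanks $G,G'$ are \emph{grounded}. The others
have capacities
\[
C_H=C_S=C_X=C_V=1,\qquad C_P=\Lambda^{-1},\qquad C_R=\gamma\Lambda^{-3},\qquad C_L=k\gamma\Lambda^{-3}.
\]
A channel $e$ has a coefficient $a_e$, a resistance $\varrho_e$ and a conductance $g_e$.
There are ten \emph{pipes}, all with $g_e=\gamma^2$:
\[
\begin{array}{c|ccccc|cc|ccc}
e&GH&HS&SX&XP&PG&HR&RX&G'H&HV&VG'\\\hline
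a_e&1-s^2&1&2&\alpha&\gamma&1&2&1-s^2&1&2\\
\varrho_e&\gamma&1/2&1/2&\gamma&\gamma&1/(2\gamma)&1/(2\gamma)&1/3&1/3&1/3
\end{array}
\]
There are also six \emph{leaks}, one \emph{neck} $RL$, and two \emph{links} to the tanks
$H_+,R_+$ of the next cell:
\[
\begin{array}{c|cccccc|c|cc}
e&HG&SG&XG&PG&VG'&RX&RL&PH_+&LR_+\\\hline
g_e&s^2&2s&\Xi&\Lambda s^2&50s&10k\gamma&k\gamma&\Lambda^2&k\gamma
\end{array}
\]
For leaks and links we take $a_e=1$ and $\varrho_e=\gamma^{-3}$. For the neck we take
$a_e=\gamma/(2r_*^2)$. Each channel is oriented from its first letter $e-$ to its second
letter $e+$.

Let a \emph{level} $x_\cT$ be given for each tank $\cT$, with $x_G=x_{G'}=0$. Define
currents $\bar Q_e$ by Kirchhoff's laws. They vanish on the neck and the links, they are
conserved at each tank, and along every cycle in the cell
\begin{equation}\label{kirch}
\sum\pm\varrho_e\bar Q_e=\sum\pm F_e,\qquad F_e=a_e(x_{e-}^2-x_{e+}^2).
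\end{equation}
Let $h_p$ be the probability density on $[0,1]$ proportional to $e^{-py}$. The flux in
$e$ is given by the formula of Scharfetter and Gummel \cite{SG}:
\begin{equation}\label{SG}
\bar\Phi_e=g_e\big(h_p(0)x_{e-}-h_p(1)x_{e+}\big),\qquad p=a_e\bar Q_e/g_e .
\end{equation}
Cell $n$ will be $\Lambda^{-n}$ times cell $0$. Its capacities are then multiplied by
$\Lambda^{-n}$ and its fluxes by $\Lambda^n$. With $D=\Lambda^{-2n}d/d\tau$, the
\emph{network equations} of cell $n$ say that $C_\cT Dx_\cT$ is the net flux into $\cT$,
where a link from cell $n-1$ is counted with the factor $\Lambda^{-1}$.

We denote the levels by the names of the tanks and omit the index $n$. Put
\begin{gather*}
Q=s^2H^2+S^2-(2-\alpha)X^2-\alpha P^2,\\
Q'=Q-S^2+R^2,\qquad Q''=s^2H^2+V^2,\qquad Q_\pm=\max(\pm Q,0).
\end{gather*}
We shall compare the network equations with the system
\begin{equation}
\left\{\begin{aligned}
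DH&=-Q_+H+Q_-(S-(1-s^2)H)-Q''H-s^2H+\Lambda(P_{n-1}-H),\\
DS&=Q_+(H-2S)+Q_-(2X-S)-2sS,\\
DX&=Q_+(2S-\alpha X)+Q_-(\alpha P-2X)-\Xi X,\\
DP&=A\Xi(Q_+X-Q_-P)-\Lambda^2s^2P+\Lambda^3(H_{n+1}-P),\\
DV&=Q''(H-2V)-50sV,\\
\Lambda^{-3}DR&=Q'_+(H-2R)+Q'_-(2X-R)+10k(X-R)\\
&\qquad+k(L-R)+k\Lambda^{-1}(L_{n-1}-R)+k\sigma_n,\\
\Lambda^{-3}DL&=R+R_{n+1}-2L,
\end{aligned}\right.\tag{ODE}\label{ODE}
\end{equation}
for $0\le n\le N$. For $n=0$ the two differences containing the index $n-1$ are omitted,
and $H_{N+1}=R_{N+1}=0$. The source $\sigma_n(\tau)\in[0,1]$ vanishes for $n<N$.

\begin{lemma}\label{lem:net}
If the levels in cells $n$ and $n\pm1$ lie in $[0,m]$ with $m\le11$, then the right sides
of the network equations and of \eqref{ODE} without source differ by at most
$C(A,\Lambda)\gamma m$.
\end{lemma}
\begin{proof}
By \eqref{kirch}, $\varrho_e\bar Q_e-F_e$ is a difference of potentials. If only one $F_e$
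is nonzero, the discrete maximum principle bounds all potential differences by $|F_e|$.
By linearity, $\varrho_e\bar Q_e=O(1)$ as $\gamma\to0$. So the current is $O(\gamma^3)$ in
the leaks and $O(\gamma)$ in the pipes $HR$, $RX$. The cycles $GHSXP$, $G'HV$ and $GHRXP$
now give the currents $Q+O(\gamma)$, $Q''+O(\gamma)$ and, through $R$,
$\gamma(Q'+O(\gamma))$. The flux \eqref{SG} differs from
$a_e((\bar Q_e)_+x_{e-}-(\bar Q_e)_-x_{e+})$ by at most $2g_em$, and from
$g_e(x_{e-}-x_{e+})$ by at most $2|a_e\bar Q_e|m$. Use the first expression for the pipes
and the second for the other channels, and divide by the capacities.
\end{proof}

The tanks have the following roles. Magnetic flux is stored in $H$. When $H$ exceeds a
threshold, $S$ starts the current $Q$, which charges the next cell through $X$ and $P$.
The tank $V$ is a safety valve which keeps $H$ bounded. The tanks $R,L$ form a fuse.
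Left alone, they stay near zero. But while the stores are charged, a high level of
$R_{n+1}$ switches $R_n$ to a high level.

\subsection*{The domain}

We first draw the chain of cells in the strip $\R\times[0,4)$ with period $6$. Put
$H,S,X,P$ at $(2,2),(3,2),(4,2),(5,2)$, put $R,L$ at $(3,3),(5,3)$, and put $V,G',G$ at
$(1,1),(2,1),(4,1)$. Draw the edges straight, separating double edges slightly, and add
vertical arms from $G$ and $G'$ to the bottom line. There are no crossings.

Identify the strip with the quadrant $\{r>0,z\ge0\}$ by means of $6-6\log_\Lambda|x|$ and
a multiple of the angle from the plane $z=0$. Then the period becomes
$x\mapsto x/\Lambda$. Mark one point of $\Sigma_0$ on each channel of cell $0$. By a
diffeomorphism supported in the interior of this part of the quadrant, repeated
periodically, we can arrange that near its marked point the edge $e$ is a vertical
segment at the radius $r_e<1$ given by
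\[
r_e^{-2}=2a_e/\gamma .
\]
For the neck, $r_e=r_*$. For the other channels define $w_e,\ell_e$ by
\begin{equation}\label{geom}
\frac{2\pi w_e}{r_e\ell_e}=g_e,\qquad\frac{6\ell_e}{\pi r_ew_e^3}=\frac{2\lambda^2}{\gamma^2}\varrho_e .
\end{equation}
For the neck put $w_e=\eps^{1/4}$ and define $\ell_e$ by the first relation. Thus $\ell_e$
is proportional to $1/\lambda$ or to $\eps^{1/4}$, and a vertical segment of length $\ell_e$
fits at each marked point. When these segments are removed, one tree remains for each tank.

We thicken the segment $e$ to a rectangle of width $w_e\eps$, and the tree $\cT$ to strips
of width $w_\cT\delta$. Within distance $\delta$ of a channel, the width of a strip is
interpolated between these two values by a fixed smooth step function. Corners are
rounded at the scale $\delta$ in a fixed way. The sets obtained by rotation about the axis
are again called channels and tanks. The constants $w_\cT$ are chosen so that
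\[
\delta^{-1}\int_\cT r^{-2}dx\to C_\cT\quad(\eps\to0),
\]
and $w_G=w_{G'}=1$.

The domain $\Omega$ consists of the cells $n\ge0$ and their mirror images. The arms of
$H_0,R_0$ which would lead to cell $-1$ are closed by smooth caps. The domain $\Omega_N$
consists of the cells $0,\dots,N$ and their mirror images, where each link of cell $N$ ends
in a grounded tank of its own, which is continued to the plane $z=0$ inside $\Sigma_{N+1}$.

The level $x_\cT$ of a function $J$ is its mean over $\cT$ with weight $r^{-2}$, and
$x_\cT=0$ for grounded tanks. So $\langle\vB\rangle_\cT=I_0x_\cT$ for the other tanks.
Means over cross-sections are taken with the same weight. We denote the local width by
$d$, with $d=\delta$ at junctions. Let $Z$ be a cell together with its incoming and
outgoing links, and with the two last grounded tanks if it is cell $N$. We magnify it to
the size of cell $0$. There are only three such sets.

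\begin{lemma}\label{lem:ineq}
Let all functions be axisymmetric, with $J=0$ on $\{z=0\}$ and $\vv=0$ on the wall. Let
$j$ be the mean of $J$ over any cross-section of a tank $\cT\subset Z$. Then
\begin{gather}
\|\vv\|_{L^2(Z)}\le C\delta\|\nabla\vv\|_{L^2(Z)},\label{poinv}\\
|j-x_\cT|^2+\int_\cT|J-x_\cT|^2\frac{dx}{d}\le\frac C\delta\int_\cT|\nabla J|^2dx,\label{poinJ}\\
\|u\|_{L^6(Z,dx/\eps)}\le K\|u\|_{H^1(Z,dx/\eps)} .\label{sob}
\end{gather}
If also $-\Delta\vv+\nabla p=\vg$ and $\dv\vv=0$, and $Z'$ is the union of $Z$ and the
adjacent cells, then
\begin{equation}\label{sup}
\|\vv\|_{L^\infty(Z)}\le K\eps\|\vg\|_{L^2(Z')}+K\eps^{-1/4}\|\nabla\vv\|_{L^2(Z')} .
\end{equation}
\end{lemma}
\begin{proof}
The meridian section is covered, with bounded overlap, by pieces of diameter comparable
to $d$. After magnification these pieces are uniformly Lipschitz, and each contains a part
of the wall. This gives \eqref{poinv}.

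Along a strip with arclength $l$ we have $|\partial_ld|\le C$. Hence two cross-sectional
means differ by at most $C(\int dl/d)^{1/2}\|\nabla J\|_2$, and across a junction they
differ by at most $C\|\nabla J\|_2$. For small $\eps$ the integral $\int dl/d$ is at most
$C/\delta$ over a tank and at most $C/\eps$ over $Z$. The deviation of a function from its
local mean is controlled by the planar Poincar\'e and Sobolev inequalities on the pieces.
This gives \eqref{poinJ} and \eqref{sob}.

Finally, the wall is uniformly smooth at the scale $h=\eps^{5/4}$. Apply the interior and
boundary $H^2$ estimates for the Stokes system \cite[Chapter IV]{G} on balls of radius
comparable to $h$. By axisymmetry, an $L^2$ norm over such a ball is at most $Ch^{1/2}$
times the norm over $Z'$. We get
$\|\vv\|_\infty\le K(h\|\vg\|_2+\|\nabla\vv\|_2+h^{-1}\|\vv\|_2)$, and \eqref{sup} follows
from \eqref{poinv}.
\end{proof}

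\subsection*{A solenoidal cut-off}

A solenoidal field $\vy\in H^1_0(\Omega_N)$ with the symmetries of $\vv$ has the form
$\curl(r^{-1}\Psi\ve_\theta)$. The stream function $\Psi$ vanishes on the outer boundary of
the upper meridian section and is constant on the boundary of each hole.

For each hole we fix a field $\vphi$ of this kind which carries the volume flux $1$ around
it. Its stream function is supported in the strips and junctions adjacent to the hole. In
a channel it is a cubic polynomial in $r$, and elsewhere it is patched together so that
\begin{equation}\label{phi}
|\vphi|\le C/d,\qquad|\nabla\vphi|\le C/d^2 .
\end{equation}
Between the cells $m$ and $m+1\le N$ there is exactly one hole, bounded by the cycle
$R,L,R_+,H_+,P,X$. Denote its field by $\vphi_m$. Let $c_m(\vy)$ be the flux of $\vy$
around it, which is the flux through the neck of cell $m$.

Let $\eta_0,\dots,\eta_N$ be a self-similar partition of unity such that $\eta_m=1$ on cell
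$m$ outside the links between cells. In each such link $\eta_m$ is a smooth monotone
function of $z$. It is constant near the ends and linear except on two end portions of
relative length $1/W$, where $|\eta_m''|\le CW\Lambda^{2m}$. Put
$\rho=\sum\Lambda^{-m}\eta_m$. A \emph{weight} is a function $\chi=\sum\chi_m\eta_m$ with
constants $\chi_m>0$ and $\Lambda^{-22}\le\chi_{m+1}/\chi_m\le\Lambda^{22}$. We write
$\|\cdot\|_\chi$ for the norm of $L^2(\chi\,dx)$.

\begin{lemma}\label{lem:cut}
For every weight $\chi$ and every $\vy$ as above there is $\vE\vy$ such that
$\chi\vy+\vE\vy$ is solenoidal and belongs to $H^1_0$, and
\begin{align}
\|\vE\vy\|_{1/\chi}&\le\tfrac14\|\vy\|_\chi,&
\|\rho\nabla\vE\vy\|_{1/\chi}&\le K\eps^{-1}\|\vy\|_\chi,\label{cut1}\\
\|\vE\vy\|_{1/\chi}&\le K\eps^{5/4}\|\rho\nabla\vy\|_\chi,&
\|\nabla\vE\vy\|_{1/\chi}&\le K\eps^{1/4}\|\nabla\vy\|_\chi .\label{cut2}
\end{align}
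\end{lemma}
\begin{proof}
Let $\Psi'$ be the stream function of $\vy'=\vy-\sum c_m\vphi_m$. It vanishes on both walls
of every link. The field $\curl(r^{-1}\chi\Psi'\ve_\theta)+\sum\chi_mc_m\vphi_m$ is
solenoidal, vanishes on the wall, and equals $\chi\vy+\vE\vy$ with
\[
\vE\vy=\nabla\chi\times r^{-1}\Psi'\ve_\theta+\sum(\chi_m-\chi)c_m\vphi_m .
\]
By scaling it suffices to estimate the terms with $m=0$. The Schwarz and Poincar\'e
inequalities in the neck give
\begin{equation}\label{neck}
|c_0|^2\le2k\gamma r_*^2\,\eps\|\vy\|^2_{L^2(\mathrm{neck})},\qquad
|c_0|^2\le C\eps^{7/2}\|\nabla\vy\|^2_{L^2(\mathrm{neck})} .
\end{equation}
The factor $\chi_0-\chi$ vanishes in and near the neck. On the rest of the support of
$\vphi_0$ we have $d\ge\eps/C$. There
\[
\|\vphi_0\|_2^2\le C'/\eps+C/\delta,\qquad\|\nabla\vphi_0\|_2^2\le C\eps^{-3}.
\]
The constant $C'$ comes from the channels, each of which contributes an absolute multiple
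of $(g_er_e^2)^{-1}$ in its own scale. So $C'$ does not depend on $r_*$, $\lambda$ or $W$.
The second term of $\vE\vy$ therefore satisfies the four estimates, with $1/8$ in place of
$1/4$, if $r_*$ is small and $W$ is large. For the first term use
$\|\Psi'\|_2\le C\eps\|\vy'\|_2\le C\eps^2\|\nabla\vy'\|_2$ in the links.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec3}

We take $\vv(0)=0$ and choose $J(0)\in C_0^\infty(H_0\cup S_0)$ with $0\le J(0)\le2$ and
with levels
\begin{equation}\label{data}
H_0=1,\qquad S_0=10s .
\end{equation}
This defines $\vb$. The source is $\sigma=k\Lambda^{2N+3}\sigma_N(\tau)\omega(\Lambda^Nx)$,
where $\omega\in C_0^\infty(R_0)$ is axisymmetric, has level $1$, and $0\le\omega\le2$.
The smooth function $\sigma_N$, with values in $[0,1]$, will be fixed later.

Let $1=\mu_0\ge\mu_1\ge\cdots$ be numbers with $\mu_{n+1}\ge\mu_n/(2\Lambda)$. In the first
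two steps we work on an interval $0\le\tau\le\bar\tau$ on which
\begin{equation}\label{hyp}
\text{all levels in cell $n$ are at most $11\mu_n$}\quad(0\le n\le N),
\end{equation}
and we assume that either $\mu\equiv1$ or $\sigma=0$ on this interval. Every statement
about cell $n$ is made in its own units, that is, after the scaling
$\vU\mapsto\Lambda^{-n}\vU(\Lambda^{-n}x,\Lambda^{-2n}t)$. This scaling preserves the values
of $J$. We then renumber the cells so that cell $n$ has the index $0$, and write $\mu$ for
$\mu_n$.

\subsection*{1st step}

We begin with estimates which are uniform in $n$, $N$ and $\bar\tau$. In the units of cell
$n$ let
\[
\chi=\sum\Lambda^{-20|m|}\eta_m,\qquad\Pi=r^{-2}J,\qquad
\cD=\eps^{-1}\int\chi\big(r^{-2}|\nabla J|^2+I_0^{-2}|\nabla\vv|^2\big)dx .
\]

\begin{lemma}\label{lem:apriori}
Assume \eqref{hyp}. For each cell, and for each $\tau$-interval $I$ of length at most $1$,
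\begin{gather}
\delta^{-1}\int_ZJ^2dx\le C\mu^2,\qquad\int_I\cD\,d\tau\le C\mu^2,\label{ap1}\\
\eps^{-1}\int_Z\Pi^4dx+\eps\int_Z|\nabla\vv|^2dx\le K\mu^4,\qquad
\eps^3\int_I\int_Z|\vv_t|^2dx\,d\tau\le K .\label{ap2}
\end{gather}
\end{lemma}
\begin{proof}
Let $\hat\chi=\sum\Lambda^{-20|m|+2m}\eta_m$, which is comparable to $\rho^{-2}\chi$. With
a constant $K_*$ to be chosen, put
\begin{gather*}
\cP=\eps^{-1}\int\chi\Pi^4dx,\qquad
\cY=\|\nabla\vv\|_\chi^2+K_*\eps^{-2}\|\vv\|_{\hat\chi}^2,\qquad
\cZ=\|\vv_t\|_\chi^2+\eps^{-2}\|\nabla\vv\|_{\hat\chi}^2,\\
\cE=\delta^{-1}\int\chi\big(r^{-2}J^2+I_0^{-2}|\vv|^2\big)dx+\eps^{13/4}\cY .
\end{gather*}
We claim that for every cell
\begin{equation}\label{barrier}
\cE<C_0\mu^2,\qquad\cP<K_1\mu^4,\qquad\eps\cY<K_2\mu^4,
\end{equation}
where $C_0,W,K_1,K_2,\eps$ are chosen in this order. This holds initially. Consider the
first time at which one of these inequalities becomes an equality for some cell. It is
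enough to show that the quantity concerned then has a negative derivative.

Up to that time the bounds for cell $m$, expressed in the units of cell $0$, lose at most a
factor $\Lambda^{10|m|}$. So they can be summed against $\chi\rho^{\pm2}$. Moreover, $\chi$
is at most $\eta_0$ plus $\Lambda^{-20}$ times the weights of the two neighbouring cells,
and similarly for $\hat\chi$. Hence at the time of equality \emph{at least half of the
quantity concerned comes from $Z$}. Below, $K'$ denotes constants which may also depend on
$K_1$ and $K_2$.

In a link write $\vv=\vv'+c_0\vphi_0$, as in Lemma~\ref{lem:cut}. By \eqref{neck},
$|c_0\vphi_0|\le K'\eps^{1/4}$ there. The embedding $H^2\subset L^\infty$ on squares of side
$w_e\eps$ gives $|\Psi'|\le C\eps\|\nabla\vv'\|_2\le K'\eps^{1/2}$. Since
$rv_z'=\partial_r\Psi'$, integration by parts in $r$ yields, for any $F$,
\begin{equation}\label{adv}
\Big|\int F\,\vv\cdot\nabla\chi\,dx\Big|\le K'\eps^{1/4}\int\chi\big(\rho^{-2}|F|+\rho^{-1}|\nabla F|\big)dx .
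\end{equation}

\emph{Estimate of $\cP$.} We have $r^{-2}\nabla J=\nabla\Pi+2r^{-1}\Pi\ve_r$. Multiply
\eqref{eqJ} by $4\chi\Pi^3$, put $u=\Pi^2$ and use \eqref{adv}. This gives
\[
\frac{d\cP}{dt}+\eps^{-1}\int\chi|\nabla u|^2dx\le(CK_1+K)\mu^4 .
\]
Suppose that $\cP=K_1\mu^4$. With norms taken in $(Z,dx/\eps)$, we have
$K_1\mu^4/2\le\|u\|_2^2\le CK_1\mu^4$ and $\|u\|_1\le CC_0W\mu^2$. From
$\|u\|_2\le\|u\|_1^{2/5}\|u\|_6^{3/5}$ and \eqref{sob} we get
$\|\nabla u\|_2^2\ge(K^{-1}K_1^{5/3}-CK_1)\mu^4$. So $d\cP/dt<0$ if $K_1$ is large.

\emph{Estimate of $\cY$.} Since $|\vf|=I_0^2r\Pi^2$, we have
$\|\vf\|_\chi^2\le CK_1\eps^{-3}\mu^4$. Apply \eqref{sup} in each cell with
$\vg=\vf-\vv_t-(\vv\cdot\nabla)\vv$, multiply by
$\|\nabla\vv\|_{L^2(Z)}\le K'\eps^{-1/2}$, and sum. After absorbing the convection term on
the right we obtain
\begin{equation}\label{conv}
\|(\vv\cdot\nabla)\vv\|_\chi\le K'\eps^{1/4}\big(\|\vf\|_\chi+\cZ^{1/2}\big).
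\end{equation}
Put $\vf_1=\vf-(\vv\cdot\nabla)\vv$. Test \eqref{eqv} with $\chi\vv_t+\vE\vv_t$ and use
\eqref{cut1}. Then test it with $\hat\chi\vv+\vE\vv$ and use \eqref{cut2} for the weight
$\hat\chi$, together with \eqref{poinv}. The results are
\begin{align*}
\tfrac d{dt}\|\nabla\vv\|_\chi^2+\|\vv_t\|_\chi^2
&\le C\|\vf_1\|_\chi^2+K\eps^{-2}\|\nabla\vv\|^2_{\hat\chi},\\
\tfrac d{dt}\|\vv\|_{\hat\chi}^2+\|\nabla\vv\|_{\hat\chi}^2
&\le K\eps^2\|\vf_1\|_\chi^2+K\eps^{5/2}\|\vv_t\|_\chi^2 .
\end{align*}
Let $K_*$ exceed the first constant $K$ by $1$. For small $\eps$, \eqref{conv} gives
\begin{equation}\label{Y}
\frac{d\cY}{dt}+\frac12\cZ\le KK_1\eps^{-3}\mu^4 .
\end{equation}
By \eqref{poinv}, the part of $\cY$ which comes from $Z$ is at most $K\eps^2\cZ$. Therefore
$\eps\cY=K_2\mu^4$ implies $d\cY/dt<0$ if $K_2$ is large.

\emph{Estimate of $\cE$.} Multiplying \eqref{eqJ} by $\chi J$, we find
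\begin{multline*}
\frac12\frac d{dt}\int\frac{\chi J^2}{r^2}+\int\frac{\chi|\nabla J|^2}{r^2}\\
=-I_0^{-2}\int\chi\vf\cdot\vv+\frac12\int\frac{J^2}{r^2}\big(\partial_z^2\chi+\vv\cdot\nabla\chi\big)
+\frac1W\int\frac{\chi\sigma J}{r^2}.
\end{multline*}
Add \eqref{eqv} tested with $I_0^{-2}(\chi\vv+\vE\vv)$, and divide by $\eps$. The two terms
containing $\chi\vf\cdot\vv$ cancel.

The function $\partial_z^2\chi$ is supported in the end portions of the links. There the
cross-sectional mean of $J$ differs from the adjacent level by at most $C(\cD/W)^{1/2}$, by
\eqref{poinJ} and the Schwarz inequality along the link. So this term contributes at most
$C\mu^2+C\cD/W$. By \eqref{adv}, the term with $\vv\cdot\nabla\chi$ contributes at most
$K'\eps^{1/4}(\mu^2+\cD)$. By \eqref{hyp} and $J\ge0$, the source contributes at most
$C\mu^2$. By \eqref{poinv}, \eqref{cut2} and \eqref{conv}, the remaining terms from
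\eqref{eqv} contribute at most
\[
K'\eps^{1/4}\mu^2\big(\mu^2+\eps^{3/2}\cZ^{1/2}\big)\le\mu^2+K'\eps^{7/2}\cZ .
\]
The last term is absorbed by adding $\eps^{13/4}W$ times \eqref{Y}. We arrive at
\begin{equation}\label{E}
\frac{d\cE}{d\tau}+\cD\le C\mu^2 .
\end{equation}
By \eqref{hyp}, \eqref{poinJ} and the Poincar\'e inequality along the channels, the part of
$\cE$ which comes from $Z$ is at most $C\mu^2+C\cD/W$. Here $C$ is independent of $C_0$,
since the terms containing $\vv$ are at most $K'\eps^2\mu^4$. So if $C_0$ is large,
$\cE=C_0\mu^2$ implies $\cD\ge W\mu^2$, and then $d\cE/d\tau<0$ for large $W$.

This proves \eqref{barrier}. The integrated bounds follow from \eqref{Y} and \eqref{E}.
\end{proof}

\subsection*{2nd step}

Next we show that the levels follow \eqref{ODE}.

\begin{lemma}\label{lem:red}
There are $C^1$ functions $\tilde x_\cT$ with $\tilde x_\cT(0)=x_\cT(0)$, which depend only
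on the past of the solution and not on the sequence $\mu$, with the following property.
Under \eqref{hyp}, in cell $n$ we have $|\tilde x_\cT-x_\cT|\le\Lambda^{-50}\mu_n$, and the
$\tilde x_\cT$ satisfy \eqref{ODE} with errors at most $\Lambda^{-50}\mu_n$.
\end{lemma}
\begin{proof}
Let $I$ be a $\tau$-interval of length at most $1$. We call a quantity \emph{negligible} if
its ratio to $\mu$ can be made arbitrarily small by taking $W$ large and then $\eps$ small,
uniformly in $I$, $n$, $N$ and the sequence $\mu$.

\emph{Volume fluxes.} Write the volume flux through $e$ as $\eps\gamma Q_e/2$. By
\eqref{neck} and \eqref{ap2}, $|Q_e|\le K\eps^{1/4}$ in the neck and the links. Take a hole
inside the cell and test \eqref{eqv} with $\eps^2\vphi$. In a channel, $\vphi$ is vertical
and independent of $z$, and $-\Delta\vphi$ is $6(\pi r_ew_e^3\eps^3)^{-1}(1+O(\eps))$ times
the unit vector in the direction of the flux. By \eqref{geom}, the viscous term in this
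channel is $\pm\lambda^2\gamma^{-1}\varrho_eQ_e+O(K\eps)$. By \eqref{phi}, the viscous term
in the tanks is at most $C(W^{-3/2}+\delta^{1/2})\cD^{1/2}$. The convection term is
$O(K\eps)$, and the term with $\vv_t$ is the $\tau$-derivative of a function of size
$K\eps^2$.

The force term $\frac12\lambda^2\int J^2\vphi\cdot\nabla r^{-2}$ vanishes in the channels.
If we replace $J$ by $x_\cT$ in each tank, the divergence theorem turns it into
$\lambda^2\gamma^{-1}\sum\pm F_e+O(\eps)$. By \eqref{poinJ} this replacement costs at most
$C(\cD/W)^{1/2}+C\cD/W$. So \eqref{kirch} holds up to these errors. Volume is conserved at
every tank, and Kirchhoff's laws have a unique solution. Hence
\begin{equation}\label{Q}
Q_e=\bar Q_e+\frac{d\xi_e}{d\tau}+E_e,\qquad|\xi_e|\le K\eps^2,\quad
|E_e|\le C\frac{1+\cD^{1/2}}{W^{1/2}}+C\frac{\cD}{W} .
\end{equation}
In the neck and the links we take $\xi_e=0$ and $E_e=Q_e$.

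\emph{Magnetic fluxes.} Parametrize a channel by $y\in[0,1]$. Let $j(y)$ be the
cross-sectional mean of $J$, and let $\eps\Phi(y)$ be the flux of $r^{-2}(J\vv-\nabla J)$
through the section. By \eqref{poinJ},
\begin{equation}\label{j}
\|j\|_{H^1(0,1)}\le C(\mu+\cD^{1/2}),\qquad|j(0)-x_{e-}|+|j(1)-x_{e+}|\le C(\cD/W)^{1/2}.
\end{equation}
The Poincar\'e inequality across the channel and \eqref{ap2} give
\[
\|\Phi-a_eQ_ej+g_ej_y\|_{L^1(0,1)}\le K\eps(\mu+\cD^{1/2}).
\]
In a channel other than the neck, \eqref{ap1} also gives $\|j\|_{L^2}\le CW^{1/2}\mu$, and
\eqref{eqJ} gives $j_\tau=-cW\Phi_y$ with a constant $0<c\le C$.

Fix $h\in C_0^\infty(0,1)$ with $\int h=1$. The bounds on $j$ and \eqref{ap1} give
$\int_I|E_e|\,\|j\|_{L^1}d\tau\le CW^{-1/2}\mu$. The term containing $d\xi_e/d\tau$ is
integrated by parts in $\tau$ and then in $y$. It is negligible, because $|Q_e|\le K$ and
so $\int_I\|\Phi\|_{L^1}d\tau\le K\mu$. Thus
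\begin{equation}\label{flux}
\int_I\!\int_0^1\Phi h\,dy\,d\tau=\int_I\!\int_0^1(a_e\bar Q_ej-g_ej_y)h\,dy\,d\tau+\text{negligible}.
\end{equation}

Now test \eqref{eqJ} with a function which equals $1$ on a tank $\cT$, not grounded, and
falls to $0$ along each adjacent channel with derivative $\pm h$. The channels contain a
negligible part of $\delta^{-1}\int r^{-2}J$, by \eqref{ap1}. So the increment of
$C_\cT x_\cT$ over $I$ is the signed sum of the quantities \eqref{flux}, plus the source,
up to a negligible error. In particular, by \eqref{j}, it is at most $C\mu|I|^{1/2}$ plus a
negligible error.

Given $\beta>0$, we can therefore divide $I$ into at most $C(\beta)$ intervals, on each of
which $a_e\bar Q_e/g_e$ stays within $\beta$ of a number $p$ from a fixed finite set. On
such an interval we use \eqref{flux} with a function $h$, fixed in advance for each $p$,
such that $\|h-h_p\|_{L^2}\le\beta$. We have
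\[
\int_0^1(pj-j_y)h_p\,dy=h_p(0)j(0)-h_p(1)j(1).
\]
By \eqref{SG}, \eqref{j} and \eqref{ap1}, the network equations with the source,
integrated over $I$, hold up to $C\beta\mu$ and a negligible error.

Let $\mathcal F_\cT$ be the expression for $Dx_\cT$ in \eqref{ODE}. Put
$e_\cT(\tau)=x_\cT(\tau)-x_\cT(0)-\int_0^\tau\mathcal F_\cT(x)$ for $\tau\ge0$, and
$e_\cT=0$ for $\tau<0$. By Lemma~\ref{lem:net}, the oscillation of $e_\cT$ on unit intervals
is an arbitrarily small multiple of $\mu$ if $\gamma,\beta,W,\eps$ are suitably chosen. Set
\[
\tilde x_\cT(\tau)=x_\cT(\tau)-e_\cT(\tau)+\int_{\tau-1}^\tau e_\cT .
\]
Then $D\tilde x_\cT=\mathcal F_\cT(x)+e_\cT(\tau)-e_\cT(\tau-1)$. The Lipschitz constant of
$\mathcal F$ depends only on $A$ and $\Lambda$, so the lemma follows.
\end{proof}

\subsection*{3rd step}

From now on the letters $H,S,\dots$ denote the functions $\tilde x_\cT$. They are
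nonnegative up to $\Lambda^{-50}\mu_n$. The errors in Lemma~\ref{lem:red} are far smaller
than every margin used below, and we do not write them. In the 3rd, 4th and 5th steps, $C$
depends only on $A$, and $o(1)$ refers to $\Lambda\to\infty$.

Put $M_n=(P_{n-1}+H_n)/2$ for $1\le n\le N$. Then
\begin{equation}\label{M}
\begin{gathered}
2DM_n=p_n-Q_+H+Q_-(S-(1-s^2)H)-Q''H-2s^2M_n,\\
p_n=\Lambda^{-2}A\Xi\,(Q_+X-Q_-P)_{n-1}.
\end{gathered}
\end{equation}
We put $M_0=H_0$, and use the first line of \eqref{ODE} in place of \eqref{M} when $n=0$.

\begin{lemma}\label{lem:bdd}
For all times and all cells,
\[
M<10,\quad S,V<6,\quad\Xi X<1000,\quad R<9,\quad L<10,\quad|P_n-H_{n+1}|<\Lambda^{-1/2}.
\]
In particular, \eqref{hyp} holds for all times with $\mu\equiv1$. Also
$|p_n|\le C\Lambda^{-2}$ and $P_N\le C\Lambda^{-3}$.
\end{lemma}
\begin{proof}
By continuity, \eqref{hyp} holds up to the first time of equality in one of these bounds.
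Up to that time $Q_+\le37$ and $Q_-\le C\Lambda^{-1/2}$. This gives the bounds on $p_n$ and
$P_N$. Each of $S,V,X,R,L$ has a negative derivative when it reaches its bound, directly
from \eqref{ODE}. The same is true of $|P_n-H_{n+1}|$, because in the units of cell $n+1$
\[
D(P_n-H_{n+1})=-2\Lambda(P_n-H_{n+1})+O(1).
\]
Also $DH_0<0$ when $H_0=10$.

Suppose that $M_n$ reaches $10$, with $n\ge1$. While $M_n\ge9$ we have
$2DM_n\le C\Lambda^{-2}-Q''H$. Since $M_n(0)=0$, there is a preceding interval of length
$\Lambda^{7/4}$ on which $H\ge9.9$, and $\int Q''=o(1)$ over this interval. But there, as
long as $V\le1$,
\[
DV\ge7.9(98s^2+V^2)-50sV\ge s^2+V^2 .
\]
So $V\ge1$ after a time $C/s=o(\Lambda^{7/4})$. This contradicts $Q''\ge V^2$.
\end{proof}

Let $\tau_n\in[0,\infty]$ be the first time at which $S_n=10s$, in the original variable
$\tau$. Thus $\tau_0=0$. We require that $\sigma_N=0$ for $\tau\le\tau_N$. This is
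meaningful because the functions $\tilde x_\cT$ depend only on the past.

\begin{lemma}\label{lem:quiet}
Fix $n\le N$ and put $\mu_m=\min(1,(2\Lambda)^{n-m})$. For $\tau\le\tau_n$, \eqref{hyp}
holds with this sequence, and
\begin{equation}\label{quiet}
\Xi X_n\le5000s^3,\qquad P_n,H_{n+1},S_{n+1}\le s^2,\qquad(Q_n)_-\le s^4 .
\end{equation}
Moreover $\tau_0\le\tau_1\le\dots\le\tau_N$. If $\sigma_N\equiv0$, then $R_m\le10^{-5}$ for
all $m$ and all times.
\end{lemma}
\begin{proof}
Put $b_m=\Lambda^{-2}\mu_m$ and $c_1=10^{-5}$. For $\tau\le\min(\tau_n,\tau_N)$ consider the
region
\begin{gather*}
\Xi X_n\le5000s^3,\qquad R_m\le c_1\mu_m,\quad L_m\le2c_1\mu_m\quad(\text{all }m),\\
P_{m-1},\,H_m,\,S_m,\,V_m,\,10X_m\le b_m\quad(m>n).
\end{gather*}
In this region \eqref{hyp} holds with room to spare, and \eqref{quiet} holds. We check that
each variable decreases when it reaches its bound.

For $X_n$ this follows from $Q_+\le221s^2$ and $S_n\le10s$. For $H_m,S_m,V_m,X_m$ with $m>n$
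it follows from the linear damping terms, since $|Q|\le Cb_m^2$. In the equation for
$P_{m-1}$, the term $A\Xi Q_+X$ is at most $Cs^5$ if $m=n+1$ and at most
$C\Lambda^{1/2}b_{m-1}^3$ otherwise. Both are $o(\Lambda^2s^2b_m)$. For $L_m$ the assertion
is clear. Finally $X_m\le c_1\mu_m/10$ for all $m$, so at $R_m=c_1\mu_m$ we have
\[
\Lambda^{-3}DR_m\le\big(11c_1+o(1)-9k+k+4k\big)c_1\mu_m<0 .
\]
Thus the region is invariant. In particular no $S_m$ with $m>n$ reaches $10s$ before $S_n$
does, so $\tau_n\le\tau_m$. If $\sigma_N\equiv0$, the computation for $R$ and $L$ applies for
all times with $\mu\equiv1$.
\end{proof}

\subsection*{4th step}

We now follow the transfer of the field to small scales.

\begin{lemma}\label{lem:fwd}
All $\tau_n$ are finite, and
\begin{gather}
\Lambda^{-2n}\le\tau_{n+1}-\tau_n\le s^{-1}\Lambda^{-2n}\qquad(n<N),\label{times}\\
H_n\ge0.45\quad\text{for }\tau_n\le\tau\le\tau_N+2\Lambda^{-2n}\qquad(n\le N).\label{charged}
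\end{gather}
\end{lemma}
\begin{proof}
We first describe a cell $m\ge1$ for $\tau\le\tau_m$, in its own units. By \eqref{M} and
\eqref{quiet},
\begin{equation}\label{up}
2DM_m\le p_m+Cs^5\le C\Lambda^{-2}.
\end{equation}
If $M_m$ reached $2.1$, it would have been at least $2$ for a time $\Lambda^2/C$. During that
time $DS\ge1.9(3.9s^2+S^2)-2sS-o(s^2)\ge s^2$, which is incompatible with $S\le10s$. So
$M_m<2.1$.

As long as $H\le3$ we have $DV<0$ at $V=s$, and hence $V\le s$. Consequently
\begin{equation}\label{low}
2DM_m\ge p_m-Cs^2 .
\end{equation}
As long as $M_m\le1/2$ we have $DS<0$ at $S=s$. So $M_m$ reaches $1/2$ before $\tau_m$, if
$\tau_m$ is finite.

We prove by induction that $\tau_n$ is finite and $M_n(\tau_n)\ge0.48$. For $n=0$ this is
\eqref{data}. Assume it for $n$, work in the units of cell $n$, and put $c_2=10^{-3}$.
Consider the maximal interval starting at $\tau_n$ on which
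\begin{equation}\label{burn}
10s\le S\le c_2,\qquad0.45\le H\le3,\qquad\Xi X\le5S^3,\qquad P\le\Lambda^{1/8}S .
\end{equation}
These inequalities hold at $\tau_n$. They imply $(1-o(1))S^2\le Q\le1.1S^2$, and therefore
\begin{equation}\label{ric}
S^2/5\le DS\le4S^2 .
\end{equation}
So the interval has length at most $1/(2s)$, and $\int Q\le6c_2$ over it. Since $V\le s$,
\eqref{M} shows that $M_n$ increases by at most $o(1)$ and decreases by at most
$18c_2+o(1)$. The bounds on $H$ are therefore never attained. The bound on $X$ persists,
because $DX<0$ when $\Xi X=5S^3$.

The bound on $P$ is clear if $n=N$. Let $n<N$. Up to the time $\tau_{n+1}$, \eqref{up} and
\eqref{ric} give
\[
M_{n+1}\le s^2+C\Lambda^2s^4+A\int Q\,\Xi X\le s+CS^4 .
\]
The link equation in \eqref{ODE} and $H_{n+1}\le2M_{n+1}$, or simply $P\le2M_{n+1}$, then give
$P\le CS$. Also $S\ge1/C$ at the moment when $M_{n+1}$ first reaches $1/2$. From that moment
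on, $P\le11\le CS$. So the bound on $P$ is never attained.

It follows that \eqref{burn} holds until $S$ reaches $c_2$, at a time $\tau_n^*$. Let
$\tau_n'$ be the time at which $S=c_2/2$. By \eqref{ric},
\begin{equation}\label{margin}
\tau_n^*-\tau_n'\ge250\Lambda^{-2n}.
\end{equation}

Again let $n<N$. By \eqref{ric}, $S$ needs a time between $500$ and $10^4$ to grow from
$c_2/4$ to $c_2/2$. After the first unit of this time $\Xi X\ge(c_2/4)^3$, since
$DX\ge1.9S^3-(\Xi+1)X$. Hence $\int Q\,\Xi X$ over this period is at least an absolute
constant $c_3>0$. We fix $A=100/c_3$. If $\tau_{n+1}>\tau_n'$, then \eqref{low} gives
$2M_{n+1}(\tau_n')\ge100-C\Lambda^2s^2$, which is impossible. So $\tau_{n+1}\le\tau_n'$.

When $M_{n+1}$ first reaches $1/2$ we have $S\ge1/C$. By \eqref{ric}, the time from that
moment to $\tau_{n+1}$ is at most $C$. As $p_{n+1}\ge0$, \eqref{low} gives
$M_{n+1}(\tau_{n+1})\ge1/2-C\Lambda^2s^2\ge0.48$. This completes the induction.

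Between $\tau_n$ and $\tau_{n+1}$ the level $S_n$ grows from $10s$ to at least $1/C$, so
\eqref{ric} gives \eqref{times}. For $n<N$ it follows that
$\tau_N-\tau_{n+1}\le2\Lambda^{-1/2}\Lambda^{-2n}$. With \eqref{margin} we obtain
$\tau_N+2\Lambda^{-2n}\le\tau_n^*$ for all $n\le N$, which proves \eqref{charged}.
\end{proof}

\subsection*{5th step}

It remains to send a signal back to large scales. Take $\vartheta\in C_0^\infty(0,1)$ with
$0\le\vartheta\le1$ and $\vartheta=1$ on $[1/4,3/4]$, and put
\[
\sigma_N(\tau)=\zeta\,\vartheta\big(\Lambda^{2N}(\tau-\tau_N)\big).
\]

\begin{lemma}\label{lem:back}
If $\zeta=1$ and $0\le n\le N$, then $R_n\ge0.1$ for
$\Lambda^{-2n}\le\tau-\tau_N\le2\Lambda^{-2n}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bdd}, $Q'=R^2+o(1)$. Let $\tau_N\le\tau\le\tau_N+2\Lambda^{-2n}$. If
$R_n\le0.1$, then \eqref{charged} gives
\[
\Lambda^{-3}DR_n\ge\tfrac14R_n^2-12kR_n+k(L_n+\sigma_n)-o(1).
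\]
The right side is positive at $R_n=0.1$. So once $R_n$ has reached $0.1$, it does not fall
below this value during the period considered. If $L_n+\sigma_n\ge0.04$, the right side is
at least $0.04k-144k^2-o(1)\ge10^{-6}$. In that case $R_n$ reaches $0.1$ within
$C\Lambda^{-3}$ time units of cell $n$.

For $n=N$ the source provides this input. Suppose that the lemma holds for $n+1$. Then
$R_{n+1}\ge0.1$ during $\Lambda^{-2}$ time units of cell $n$, all before
$\tau_N+\Lambda^{-2n}$. By the last line of \eqref{ODE}, $L_n\ge0.04$ after the first
$C\Lambda^{-3}$ of them. Since $C\Lambda^{-3}=o(\Lambda^{-2})$, the lemma holds for $n$.
\end{proof}

All parameters are now fixed, and from here on constants may depend on all of them. Put
$T_n^N=W\tau_n$, and let the sets $H,R$ be the tanks $H_0,R_0$. Let $\vg_N$ be
$I_0W^{-1}r^{-1}\sigma\ve_\theta$ for $\zeta=1$, extended by symmetry. It has size
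$C\Lambda^{3N}$ on a set of volume $C\Lambda^{-3N}$ during a time $W\Lambda^{-2N}$, which gives
the stated bound. Assertion (i) follows from Lemma~\ref{lem:apriori}, whose hypothesis is
provided by Lemmas~\ref{lem:bdd} and \ref{lem:quiet}. Assertion (ii) is Lemma~\ref{lem:fwd},
and (iii) follows from Lemmas~\ref{lem:quiet} and \ref{lem:back}.
Theorem~\ref{thm1} is proved.

\section{Proof of Theorem~\ref{thm2}}\label{sec4}

Each set $Z$ is a connected Lipschitz domain away from the axis, $J$ vanishes on a part of
its boundary, and $|\curl\vB|=I_0r^{-1}|\nabla J|$. Summing the scaled Poincar\'e and Sobolev
inequalities over the cells, we obtain, for fields in our symmetry class,
\begin{equation}\label{S}
\|\vU\|_{H^1}+\|\vU\|_6\le C(\|\nabla\vv\|_2+\|\curl\vB\|_2)
\end{equation}
in $\Omega_N$, with $C$ independent of $N$.

Let $\vU_N$ be the solution of Theorem~\ref{thm1} for an arbitrary $\zeta_N\in[0,1]$. By (i)
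of that theorem,
\[
|\{|\vU_N(t)|>h\}|\le C\sum_m\min(\Lambda^{-3m},\Lambda^mh^{-4})\le Ch^{-3}.
\]
So $\vU_N$ is bounded in $L^\infty(L^{3,\infty})$. By the energy identity and \eqref{S}, it
is bounded in $L^\infty(L^2)\cap L^2(H^1\cap L^6)$. Since
$\|\vU\|_4^2\le C\|\vU\|_{L^{3,\infty}}\|\vU\|_6$, it is bounded in $L^4(L^4)$.

Away from the origin, $\partial_t\vv_N$ is locally bounded in $L^2(L^2)$, and
$\partial_t\vB_N$ is bounded in $L^2(H^{-1})$. By the Aubin--Lions lemma a subsequence
converges in $L^2((\Omega\cap\Sigma_m)\times(0,t_1))$ for all $m$ and $t_1$. It also
converges weakly in $L^2(\Omega\cap\Sigma_m)$, locally uniformly in $t$. In particular the
mean values over tanks converge locally uniformly in $t$. The limit $\vU$ satisfies the same
bounds, takes the data $(0,\vb)$, and satisfies \eqref{weak} for test fields which vanish
near the origin.

A point has zero capacity, so such test fields are dense in $H^1(\Omega)$. They are dense in
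$H^1_{0,\sigma}(\Omega)$ by definition. The quadratic terms belong to $L^2(L^2)$, and hence
\eqref{weak} holds for all test fields.

To see that $\vv(t)\in H^1_{0,\sigma}(\Omega)$, use the formula in the proof of
Lemma~\ref{lem:cut} with $\chi_m=1$ for $m\le n$ and $\chi_m=0$ for $m>n$. The resulting
fields are solenoidal and belong to $H^1_0$ of a Lipschitz subdomain, so they belong to
$H^1_{0,\sigma}(\Omega)$. They converge to $\vv(t)$ in $H^1$ as $n\to\infty$.

Now $\vU_t$ belongs to $L^2$ with values in the dual of $H^1_{0,\sigma}\times H^1$. As in
Lions \cite{Li}, $\vU$ is continuous in $L^2$ and is an admissible test function. The cubic
terms cancel, as one sees by approximating $\vv$ by elements of $C^\infty_{0,\sigma}$.
Therefore \emph{every such limit is a Leray--Hopf solution with energy equality of the
unforced problem}.

We first choose a subsequence along which $T_n^N\to T_n$ for all $n$, $T_N^N\to T$, and the
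solutions with $\zeta=0$ converge. All further subsequences are taken from this one. By
Theorem~\ref{thm1} (ii),
\begin{equation}\label{T}
W\Lambda^{-2n}\le T-T_n\le C\Lambda^{-2n}.
\end{equation}
The solution $\vU_N$ does not depend on $\zeta_N$ for $t\le T_N^N$. So all limits coincide on
$[0,T]$.

By Theorem~\ref{thm1} (iii), the limits obtained with $\zeta_N=0$ and with $\zeta_N=1$ differ
at each time $T+\frac32W\Lambda^{-2n}$. This proves (iii). Next let $0.01<\kappa<0.09$. For
large $N$, continuity in $\zeta$ gives $\zeta_N$ such that
\[
\langle\vB_N(T+\tfrac32W)\rangle_R=\kappa I_0 .
\]
The limit has the same mean value. Thus different values of $\kappa$ give different solutions.

Let $T_n\le t<T_{n+1}$. Then $\langle\vB(t)\rangle_{\Lambda^{-m}H}\ge0.4I_0$ for $0\le m\le n$.
The sets $\Lambda^{-m}H$ are disjoint, so $\|\vB(t)\|_\infty\ge c\Lambda^n$ and
$\|\vB(t)\|_3^3\ge c(n+1)$. Together with \eqref{T} this proves (ii).

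It remains to prove the regularity in (i). Let $T'<T_n$ and let $N$ be large. By the improved
bound in Theorem~\ref{thm1} (i), $\|\vU_N(t)\|_4$ is bounded on $[0,T']$ uniformly in $N$.
Differentiate the equations in time and use \eqref{S}. This gives
\[
\frac d{dt}\|\partial_t\vU_N\|_2^2+c\|\partial_t\vU_N\|_{H^1}^2\le C\|\vU_N\|_4^8\,\|\partial_t\vU_N\|_2^2 .
\]
Since $\vb\in C^\infty_{0,\sigma}$, the norm $\|\partial_t\vU_N(0)\|_2$ is bounded. Hence
$\vU_t\in L^\infty(0,T';L^2)$.

In the units of cell $m$, the $L^2(Z)$ norm of $\vU_t$ is therefore at most
$C\Lambda^{-3m/2}$. The $L^4(Z)$ norm of $\vU$ and the $H^1(Z)$ norm of $\vv$ are at most
$C(2\Lambda)^{-m}$. We regard \eqref{eqv} and \eqref{eqJ} at a fixed time as elliptic
equations in two variables. The local estimates for the Stokes and Neumann problems, with the
usual bootstrap for the convection terms, give $\|\vU\|_{H^2(Z)}\le C(2\Lambda)^{-m}$. In the
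original variables this means that on cell $m$
\[
|\vU|\le C2^{-m},\qquad\|\nabla\vU\|_{L^3}\le C(2\Lambda)^{-m}.
\]
So $\vU\in L^\infty(0,T';L^\infty\cap W^{1,3})$. The same energy estimate, multiplied by powers
of $t$, bounds all higher time derivatives in $H^1$ on compact subintervals of $(0,T)$.
Elliptic regularity then gives smoothness on $(\overline\Omega\setminus\{0\})\times(0,T)$.
Theorem~\ref{thm2} is proved.

\end{document}
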